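# Pure-Duel: Gap Amplification for Three-Player Nash Equilibria

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that finding a constant-approximate Nash equilibrium in normal form has a complete problem with three players and an explicit constant. For every $k\ge2$, $\delta>0$ and $\varepsilon<1/100$, finding a $\delta$-Nash equilibrium of a $k$-player game reduces in deterministic polynomial time to finding an $\varepsilon$-Nash equilibrium of a three-player game. The result is unconditional. In particular, a polynomial-time algorithm for $0.009$-Nash equilibria of three-player games would give a PTAS for every fixed number of players. The previous amplification theorem used a number of players depending on $k$ and $\delta$.

The proof goes through a new intermediate problem, Pure-Duel, in which the gates of Pure-Circuit examine a probability distribution and determine which of its elements survive a challenge.

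## 1 Introduction

Consider games with $k$ players and rational payoffs in $[0,1]$, given by their full payoff tables. In an $\varepsilon$-Nash equilibrium ($\varepsilon$-NE), no player can gain more than $\varepsilon$ by deviating. We write $(k,\varepsilon)$-Nash for the problem of finding one, and $N$ for the input length.

At inverse-polynomial accuracy, the problem is PPAD-complete for every fixed $k\ge2$ [DGP09, CDT09], so all of these problems are equivalent. At constant accuracy, a similar theory exists for succinct games with many players. Rubinstein [Rub18] proved PPAD-hardness for a small unspecified constant. Deligkas, Fearnley, Hollender and Melissourgos [DFHM24] then introduced Pure-Circuit and used it to obtain explicit constants, several of them tight.

Normal-form games have resisted this treatment. For constant $k$ and $\varepsilon$ they can be solved in time $N^{O(\log N)}$ [LMM03], so PPAD-hardness is not expected. Polynomial time is known to suffice for error about $0.31$ with two players [LL26], and about $1/2$ with three (see [DLWZ26]). The lower bounds assume the Exponential Time Hypothesis for PPAD and concern sufficiently small errors [BPR16, Rub16, Gol26]. They use reductions of subexponential size from other problems, and so do not relate the problems $(k,\varepsilon)$-Nash to one another. For instance, error $0.001$ could have been easy and error $10^{-100}$ hard.

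The closest earlier work is by Deng, Li, Wang and Zhang [DLWZ26]. They reduce $(k,\delta)$-Nash to $(C,\varepsilon)$-Nash in polynomial time, for any $\varepsilon<1$. Their payoffs are computed from the independent choices of many players, and the number $C$ depends on $k$ and $\delta$. This leaves open whether any single problem is as hard as all the others.

**Our contribution.** We show that there is such a problem.

**Theorem 1.1.** *Fix $k\ge2$, $\delta>0$ and $0<\varepsilon<1/100$. There is a deterministic polynomial-time reduction from $(k,\delta)$-Nash to $(3,\varepsilon)$-Nash.*

The reduction constructs one three-player game and decodes any $\varepsilon$-NE of it. Only the degree of the polynomial depends on $k$ and $\delta$. The theorem has the following consequences, which we derive in Section 4.2.

- All problems $(k,\varepsilon)$-Nash with $k\ge3$ and $0<\varepsilon<1/100$ are polynomial-time equivalent.
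- Either every fixed number of players admits a PTAS, or no polynomial-time algorithm achieves a constant error below $1/100$ with three players.
- For every $\varepsilon<1$ there is one number of players $C(\varepsilon)$ for which $(C(\varepsilon),\varepsilon)$-Nash is complete in the same sense.
- Under the Exponential Time Hypothesis for PPAD, $(3,\varepsilon)$-Nash requires quasi-polynomial time for every $\varepsilon<1/100$.

**Open Questions.** The theorem stops short in two respects.

- Do two players suffice? Our construction needs one player to examine independent samples from two others.
- What is the right constant for three players? We have no reason to believe that $1/100$ is tight. The thresholds for multi-action polymatrix games, asked for in [DFHM24], are also not settled here.

### 1.1 Proof Overview for Our Main Result

In an $\varepsilon$-NE, a player can put probability about $\varepsilon$ on arbitrary actions. This is far larger than the accuracy $\delta$ that we want to recover. Three ideas deal with it.

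1. **One player can audit many gates.** Averaging payoffs over $m$ gates would lose a factor of $m$. Instead, players 1 and 2 each hold a copy of a circuit, and player 3 chooses one gate to audit. Every gate is then correct up to $4\varepsilon$, however many gates there are. Error restoration in the style of von Neumann [vN56] turns these noisy gates into the gates of Pure-Circuit. Our circuit has polynomially many nodes, so an action cannot list their values. It has constant depth, however, so an action can list a constant number of samples on which every node is evaluated.

2. **Medians are insensitive to the noise.** We take a distribution over sparse mixed profiles of the original game. The circuit computes an approximate median of every payoff statistic under this distribution. The purification technique of [DFHM24] makes this table of medians well defined to any constant precision.

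3. **A duel forces concentration.** Profiles compete to be a best response to the table, with a small quadratic penalty for their distance from it. Suppose that the winners were far from the table. They lie on both sides of every median, so their average would be closer, and it would beat them. Hence the winners agree with the table and are nearly best responses to it. Their average is a $\delta$-NE.

Several other ingredients have precedents. Sparse profiles come from Althöfer [Alt94] and [LMM03], and actions that catch an opponent are used in [Alt94, BPR16]. Auxiliary players that compute products appear in [Bub79, DGP09]. Quadratically penalized best responses appear in Geanakoplos [Gea03].

## 2 The Pure-Duel Problem

**The gates.** We use the gates of [DFHM24]. Nodes take values in $\{0,1,\bot\}$, and the values $0$ and $1$ are called *pure*.

- NOT negates a pure input.
- AND outputs $1$ if both inputs are $1$, and outputs $0$ if either input is $0$.
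- OR outputs $0$ if both inputs are $0$, and outputs $1$ if either input is $1$.
- PURIFY has one input and two outputs. A pure input is copied to both outputs, and in every case at least one output is pure.

There are no other constraints on the outputs.

**The duel.** Our circuits are acyclic. Their inputs report which events are likely under a distribution $\mu$, and their outputs say whether one element is *safe* against another. The outputs in turn constrain $\mu$: if a challenger is safe against almost all of $\mu$, then it may defeat only a small part of $\mu$.

**Definition 1** (Pure-Duel). An instance consists of an explicitly listed set $\Omega$ and an acyclic circuit of the above gates, with unrestricted fan-out. Each input node $u$ is labelled by a set $E_u\subseteq\Omega$. Each ordered pair $(\alpha,\beta)\in\Omega^2$ has a designated node $\mathrm{safe}(\alpha,\beta)$.

A solution is a distribution $\mu$ on $\Omega$ and an assignment $\mathbf x$ satisfying all gates, such that the following hold.

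**(S1)** For every input node $u$, we have $\mathbf x[u]=0$ if $\mu(E_u)\le1/5$, and $\mathbf x[u]=1$ if $\mu(E_u)\ge4/5$.

**(S2)** For every $\beta\in\Omega$,
$$\Pr_{\alpha\sim\mu}\big[\mathbf x[\mathrm{safe}(\alpha,\beta)]=0\big]\le0.194+2\Pr_{\alpha\sim\mu}\big[\mathbf x[\mathrm{safe}(\beta,\alpha)]\ne1\big].$$

Theorem 1.1 is the composition of the next two results, proved in Sections 3 and 4.1. Together with Nash's theorem, the second also shows that solutions exist.

**Theorem 2.1.** *For every $k\ge2$ and $\delta>0$ there is a constant $d$ such that $(k,\delta)$-Nash reduces in polynomial time to Pure-Duel with circuits of depth at most $d$.*

**Theorem 2.2.** *For every constant $d$ and $0<\varepsilon<1/100$, Pure-Duel with circuits of depth at most $d$ reduces in polynomial time to $(3,\varepsilon)$-Nash.*

We need two facts about the gates. The first is from [DFHM24], and the second is the classical hazard-free construction [Huf57]. A *resolution* of a string over $\{0,1,\bot\}$ replaces each $\bot$ by a bit.

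**Lemma 2.3.**

1. *In a binary tree of PURIFY gates, at most one leaf has value $\bot$. If the root is pure, then all leaves have its value.*
2. *Every Boolean function $h$ of $m$ nodes has a circuit, of size and depth bounded in terms of $m$, that outputs $b$ whenever $h$ equals $b$ on all resolutions of the values of those nodes.*

*Proof.* A pure node passes its value to its whole subtree, and every internal node has a pure child. This gives part 1.

For part 2, take the OR of all conjunctions of literals that imply $h$. Input nodes labelled $\Omega$ and $\emptyset$ supply the constants needed for an empty conjunction or disjunction. If all resolutions give $1$, then the pure values form one of these conjunctions, and it evaluates to $1$. If all resolutions give $0$, then each conjunction contains a literal with value $0$, since otherwise some resolution would satisfy it. ∎

## 3 Hardness of Pure-Duel

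This section proves Theorem 2.1. Let $u_1,\dots,u_k:[n]^k\to[0,1]$ be the payoffs of the given game, and assume that $\delta\le1$ is rational. Set
$$\lambda=\frac{\delta}{4k},\qquad \gamma=\frac1T,\qquad J=T^2,\qquad M=2T^5.$$
Here $T\ge5000$ is an integer depending only on $k$ and $\delta$, which we fix in Lemma 3.5. Note that $\lambda\le1/8$.

Let $X$ be the set of mixed profiles, and let $X_M$ consist of those whose probabilities are multiples of $1/M$. Averages of profiles are taken player by player.

### 3.1 Tests, Tables and Traps

A *test* is a function
$$\psi(p)=u_i(p_I,a_{-I})\qquad(p\in X),$$
specified by a player $i$, a nonempty set $I\subseteq[k]$, and pure actions $a_{-I}$ for the other players. The players in $I$ mix independently according to $p$. The test is *linear* if $|I|=1$.

A *table* $c$ assigns a number $c(\psi)\in[0,1]$ to every test. It need not come from a profile. Writing $\psi_{i,a}(p)=u_i(a,p_{-i})$, define
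$$\operatorname{dist}(x,c)=\max_{\varphi\text{ linear}}|\varphi(x)-c(\varphi)|,\qquad S_c(x)=\frac1k\sum_{i=1}^k\mathbb E_{a\sim x_i}\,c(\psi_{i,a}).$$
The function $S_c$ is affine in $x$. It is the average payoff that the table promises to the strategies in $x$.

A *trap* is a test $\psi=u_i(\,\cdot\,,a_{-I})$ together with a player $j\in I$. For pure actions $b$ of the players in $I\setminus\{j\}$, let $\varphi_b(p)=u_i(p_j,b,a_{-I})$, which is a linear test. The *gap* of the trap at $p$ is
$$\operatorname{gap}_c(p)=\Big|\,\mathbb E_{b\sim p_{I\setminus\{j\}}}\big[\varphi_b(p)-c(\varphi_b)\big]\Big|\in[0,1].$$
Note that $\mathbb E_b\,\varphi_b(p)=\psi(p)$. If $\psi$ is linear, then the gap is $|\psi(p)-c(\psi)|$.

### 3.2 Reduction from $(k,\delta)$-Nash to Pure-Duel

The elements of $\Omega$ are the triples $\alpha=(p,r,w)$, where

- $p\in X_M$ is a profile;
- $r\in\{\gamma,2\gamma,\dots,1\}$ is a declared radius;
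- $w$ is a list of $J$ traps.

There are $n^{O(1)}$ such triples. Given a table $c$, the *merit* of $\alpha$ is
$$m_c(\alpha)=S_c(p)-\lambda r^2.$$
For $t\in\{2,3,4\}$, a trap *$t$-catches* $\alpha$ if $\operatorname{gap}_c(p)>r+t\gamma$.

In what follows, $(\mu,\mathbf x)$ is an arbitrary solution of the instance being constructed.

**Step 1: Purification stage.** For each test $\psi$ and each $j\in[T]$, create an input node labelled by
$$\{(p,r,w):\psi(p)\ge j\gamma\},$$
and attach to it a tree of PURIFY gates with $T$ leaves. Each test thus has $T^2$ leaves. Let $c(\psi)$ be the fraction of them with value $1$. From now on, $c$ denotes this table.

**Lemma 3.1** (Median Lemma). *For every test $\psi$, each of the events $\psi(p)>c(\psi)+\gamma$ and $\psi(p)<c(\psi)-\gamma$ has $\mu$-probability less than $4/5$.*

*Proof.* Suppose that the first event has probability at least $4/5$, and let $j\gamma$ be the least multiple of $\gamma$ above $c(\psi)$. By (S1), the inputs $1,\dots,j$ have value $1$, and so do their leaves. Then $c(\psi)\ge j\gamma$, a contradiction.

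Suppose that the second event has probability at least $4/5$, and let $j\gamma$ be the largest multiple of $\gamma$ that is at most $c(\psi)$. Then $j\ge1$, and the inputs $j,\dots,T$ have value $0$. Hence $c(\psi)\le(j-1)\gamma$, again a contradiction. ∎

**Step 2: Duel stage.** Say that $\alpha$ is *safe against* $\beta$ under a table if both of the following hold.

- No trap of $\beta$ $3$-catches $\alpha$.
- Either some trap of $\alpha$ $3$-catches $\beta$, or the merit of $\alpha$ is at least the merit of $\beta$ minus $5\gamma$.

The profiles in $X_M$ have constant support size, so for a fixed pair this predicate depends on a constant number of table entries. Reading each entry as the fraction of ones among its leaves makes the predicate a Boolean function of a constant number of nodes. We let $\mathrm{safe}(\alpha,\beta)$ compute this function using Lemma 2.3.

The construction is now complete. It takes polynomial time, and the circuit has constant depth.

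**Lemma 3.2** (Duel Lemma). *With catches and merits taken under $c$, the following hold.*

1. *Suppose that no trap of $\beta$ $2$-catches $\alpha$. If some trap of $\alpha$ $4$-catches $\beta$, or if $m_c(\alpha)\ge m_c(\beta)-3\gamma$, then $\mathbf x[\mathrm{safe}(\alpha,\beta)]=1$.*
2. *Suppose that no trap of $\alpha$ $2$-catches $\beta$. If some trap of $\beta$ $4$-catches $\alpha$, or if $m_c(\alpha)<m_c(\beta)-7\gamma$, then $\mathbf x[\mathrm{safe}(\alpha,\beta)]=0$.*

*Proof.* At most $T$ of the $T^2$ leaves of a test have value $\bot$. Every resolution therefore gives a table within $\gamma$ of $c$ in each entry. This changes each gap and each merit by at most $\gamma$. Under the stated conditions all resolutions give the claimed answer, and Lemma 2.3 applies. ∎

**Step 3: The challenger.** We now identify a large set of good elements under $\mu$.

Build a list $w^*$ greedily. As long as some trap $4$-catches a set of mass more than $1/J$ among the elements not yet $4$-caught, add that trap. This stops after fewer than $J$ steps, and we pad the list arbitrarily to length $J$. Let $U$ be the set of elements that no trap of $w^*$ $4$-catches.

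Every trap $4$-catches mass at most $1/J=\gamma^2$ inside $U$. Hence, for every trap and every $H\subseteq U$ with $\mu(H)\ge\gamma$,
$$\mathbb E\big[(\operatorname{gap}_c(p)-r)^+\mid H\big]\le5\gamma.\tag{1}$$

Next, define
$$m^*=\max\big\{S_c(x)-\lambda r^2:\ x\in X,\ r\in\{\gamma,\dots,1\},\ \operatorname{dist}(x,c)\le r\big\},$$
and let $(x^*,r^*)$ attain the maximum. For $x\in X$ and $t\in[0,1]$, we have
$$\operatorname{dist}(x,c)\le t+6\gamma\quad\Longrightarrow\quad m^*\ge S_c(x)-\lambda t^2-2\gamma.\tag{2}$$
Indeed, some radius $r\le t+7\gamma$ is feasible for $x$, and $\lambda(t+7\gamma)^2\le\lambda t^2+15\lambda\gamma$.

The set of good elements is
$$G=\{\alpha\in U:m_c(\alpha)\ge m^*-8\gamma\}.$$

**Lemma 3.3** (Challenger Lemma). $\mu(G)\ge0.805$.

*Proof.* First we show that $H=\{\alpha\in U:m_c(\alpha)>m^*+2\gamma\}$ has mass less than $\gamma$. Suppose otherwise, and put $\bar x=\mathbb E[p\mid H]$ and $\bar r=\mathbb E[r\mid H]$. Applying (1) to the linear tests gives $\operatorname{dist}(\bar x,c)\le\bar r+5\gamma$. By (2) and Jensen's inequality,
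$$m^*\ge S_c(\bar x)-\lambda\bar r^2-2\gamma\ge\mathbb E[m_c\mid H]-2\gamma>m^*,$$
which is impossible.

Consider the random challenger $\beta=(\hat p,r^*,w^*)$, where $\hat p_i$ is the empirical distribution of $M$ samples from $x_i^*$, and all samples are independent.

Fix a trap, and condition on $\hat p_{I\setminus\{j\}}$. The expression inside the absolute value in $\operatorname{gap}_c(\hat p)$ then has variance at most $1/M$. Its mean is an average of terms $\varphi_b(x^*)-c(\varphi_b)$, and so has absolute value at most $r^*$. By Chebyshev's inequality, the trap $2$-catches $\beta$ with probability at most $1/(M\gamma^2)$. In the same way, $m_c(\beta)<m^*-\gamma$ has probability at most $1/(M\gamma^2)$.

Since $(J+1)/(M\gamma^2)\le\gamma$, for each fixed $\alpha$ the following holds with probability at least $1-\gamma$:
$$\text{no trap of }\alpha\ 2\text{-catches }\beta,\quad\text{and}\quad m_c(\beta)\ge m^*-\gamma.\tag{3}$$
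When (3) holds, the Duel Lemma gives $\mathbf x[\mathrm{safe}(\beta,\alpha)]=1$ if $\alpha\notin H$. It also gives $\mathbf x[\mathrm{safe}(\alpha,\beta)]=0$ if $\alpha\notin G$. Averaging (S2) over $\beta$, we obtain
$$\mu(\Omega\setminus G)-\gamma\le0.194+2(\gamma+\gamma).$$
The lemma follows because $5\gamma\le0.001$. ∎

**Step 4: Averaging.** The output of the reduction is
$$z=\mathbb E[p\mid G].$$
It is computable in polynomial time from $(\mu,\mathbf x)$, since $w^*$ is found greedily and $m^*$ by solving $T$ linear programs.

Let $\theta=1-0.8/0.805=1/161$. Lemmas 3.1 and 3.3 show that, for every test $\psi$,
$$\Pr[\psi(p)\le c(\psi)+\gamma\mid G]\ge\theta,\qquad\Pr[\psi(p)\ge c(\psi)-\gamma\mid G]\ge\theta.\tag{4}$$

**Lemma 3.4** (Concentration Lemma). *Let $\rho=\sqrt{10\gamma/(\lambda\theta)}+5\gamma$. Then every test satisfies*
$$|\psi(z)-c(\psi)|\le\gamma+2k\rho/\theta.$$

*Proof.* All expectations in this proof are conditioned on $G$.

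We first show that the declared radii are small. Let $\sigma^2=\mathbb E\,r^2$, and let $\varphi$ be a linear test. By (4), the event $A=\{\varphi(p)>c(\varphi)+\gamma\}$ has probability at most $1-\theta$. By (1) and Cauchy–Schwarz,
$$\varphi(z)-c(\varphi)\le\gamma+\mathbb E[r\mathbf 1_A]+5\gamma\le\sqrt{1-\theta}\,\sigma+6\gamma.$$
The same bound holds for $c(\varphi)-\varphi(z)$. We may therefore apply (2) with $t=\sqrt{1-\theta}\,\sigma$, which gives
$$m^*\ge S_c(z)-\lambda(1-\theta)\sigma^2-2\gamma=\mathbb E\,m_c+\lambda\theta\sigma^2-2\gamma\ge m^*+\lambda\theta\sigma^2-10\gamma.$$
Thus $\sigma+5\gamma\le\rho$. Using (1) again, every trap has $\mathbb E\operatorname{gap}_c(p)\le\rho$. In particular, $\operatorname{dist}(z,c)\le\rho$.

Next we prove, by induction on $|I|$, that every test satisfies
$$\mathbb E\,|\psi(p)-\psi(z)|\le2|I|\rho.\tag{5}$$
Choose $j\in I$. By the definition of the gap of the corresponding trap,
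$$\big|\psi(p)-u_i(p_{I\setminus\{j\}},z_j,a_{-I})\big|\le\operatorname{gap}_c(p)+\operatorname{dist}(z,c).$$
The right-hand side has expectation at most $2\rho$, which settles the case $|I|=1$. If $|I|>1$, then $u_i(p_{I\setminus\{j\}},z_j,a_{-I})$ is a fixed convex combination of tests with player set $I\setminus\{j\}$, and its value at $p=z$ is $\psi(z)$. The induction hypothesis gives (5).

Finally, (4) and (5) imply $\theta\,(|\psi(z)-c(\psi)|-\gamma)\le2k\rho$. ∎

**Correctness.** It remains to choose $T$.

**Lemma 3.5** (Solution Lemma). *If $T$ is large enough in terms of $k$ and $\delta$, then $z$ is a $\delta$-NE.*

*Proof.* Put $e=\gamma+2k\rho/\theta$, which tends to $0$ as $T\to\infty$. Choose $T$ so that $8\gamma+2e\le\lambda$.

The radius $r=1$ is feasible for every $x\in X$, so
$$S_c(z)\ge\mathbb E[m_c\mid G]\ge m^*-8\gamma\ge S_c(x)-\lambda-8\gamma.$$
By Lemma 3.4, $S_c(x)$ is within $e$ of $\frac1k\sum_iu_i(x_i,z_{-i})$ for every $x$. Hence
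$$\sum_{i=1}^k\big(u_i(x_i,z_{-i})-u_i(z)\big)\le k(\lambda+8\gamma+2e)\le2k\lambda<\delta.$$
Taking $x$ to differ from $z$ in the strategy of one player proves the lemma, and with it Theorem 2.1. ∎

## 4 Applications

### 4.1 Three-Player Games

We now prove Theorem 2.2. Let $\eta=4\varepsilon<0.04$.

**An arithmetic circuit.** We first translate the Pure-Duel circuit into an acyclic arithmetic circuit. A *base node* is labelled by a function $F:\Omega\to[0,1]$. Every other node $v$ has an ordered pair of children, possibly equal, and is labelled by one of the functions
$$Q_v(x,y)\in\{x,\ \ xy,\ \ x+y-xy,\ \ 1-xy\}.$$

A *restoration round* on a node $v$ creates a node $v'$ labelled $xy$ with children $(v,v)$, and then a node labelled $x+y-xy$ with children $(v',v')$. Each Pure-Duel node is represented by the result of $\lceil1/(0.04-\eta)\rceil$ successive rounds on a *raw node*. The raw nodes are given below, where $u$ and $u'$ stand for the representatives of the gate's inputs.

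| Pure-Duel node | Label of raw node | Children |
|---|---|---|
| input with set $E$ | $x$ | two copies of the base node $F=0.2+0.8\cdot\mathbf 1_E$ |
| NOT$(u)$ | $1-xy$ | $(u,u)$ |
| AND$(u,u')$ | $xy$ | $(u,u')$ |
| OR$(u,u')$ | $x+y-xy$ | $(u,u')$ |
| first output of PURIFY$(u)$ | $xy$ | $(u,u)$ |
| second output of PURIFY$(u)$ | $x+y-xy$ | $(u,u)$ |

The arithmetic circuit has polynomial size and constant depth $L$.

Unfolding a node $v$ into a formula gives an ordered binary tree $\tau(v)$, which we call its *shape*. Let $q$ label the leaves of $\tau(v)$ by elements of $\Omega$. We define $\operatorname{val}_v(q)\in[0,1]$ by applying each base function to the label of its leaf and evaluating the formula.

**The game.** An action of player $o\in\{1,2\}$ specifies a labelling $q^o_\tau$ of the leaves of every ordered binary tree $\tau$ of depth at most $L$. The number of such trees is constant, so there are $|\Omega|^{O(1)}$ actions. Let $\alpha$ denote player 1's label for the one-leaf tree.

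Player 3 has two kinds of actions. Each defines a *discrepancy* $D\in[-1,1]$, and her payoff is $(1+D)/2$.

- An *audit* specifies a player $o\in\{1,2\}$, a sign $s\in\{+1,-1\}$, and a node $v$ with children $(u,u')$. The discrepancy is
$$D=s\Big[\operatorname{val}_v(q^o_{\tau(v)})-Q_v\big(\operatorname{val}_u(q^1_{\tau(u)}),\operatorname{val}_{u'}(q^2_{\tau(u')})\big)\Big].$$
Player $o$ receives $1-\operatorname{val}_v(q^o_{\tau(v)})$ if $s=+1$, and $\operatorname{val}_v(q^o_{\tau(v)})$ if $s=-1$. The other of the first two players receives $0$.

- A *challenge* specifies $\beta\in\Omega$. Let $v$ and $v'$ represent $\mathrm{safe}(\beta,\alpha)$ and $\mathrm{safe}(\alpha,\beta)$, respectively. The discrepancy is
$$D=\tfrac12\Big[\operatorname{val}_v(q^2_{\tau(v)})-\operatorname{val}_{v'}(q^2_{\tau(v')})\Big].$$
Player 1 receives $\frac12-D$, and player 2 receives $0$.

All payoffs lie in $[0,1]$, and the table can be computed in polynomial time.

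Fix an $\varepsilon$-NE. Let $\mu$ be the distribution of $\alpha$, and define
$$A_v=\mathbb E\operatorname{val}_v(q^1_{\tau(v)}),\qquad B_v=\mathbb E\operatorname{val}_v(q^2_{\tau(v)}).$$
We use the same notation for a Pure-Duel node and its representative.

**Lemma 4.1** (Audit Lemma). *For every node $v$ with children $(u,u')$, both $A_v$ and $B_v$ are within $\eta$ of $Q_v(A_u,B_{u'})$. For every $\beta\in\Omega$,*
$$\mathbb E_{\alpha\sim\mu}\big[B_{\mathrm{safe}(\beta,\alpha)}-B_{\mathrm{safe}(\alpha,\beta)}\big]\le2\eta.$$

*Proof.* Consider the following deviation of player $o\in\{1,2\}$. For each tree with left subtree $\tau$ and right subtree $\tau'$, she draws the two halves of its labelling independently from the equilibrium distributions of $q^1_\tau$ and $q^2_{\tau'}$. Each $Q_v$ is affine in each argument. So for all nodes $v$ at once, the expected value of her copy of $v$ becomes $Q_v(A_u,B_{u'})$.

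Since players 1 and 2 randomize independently, this is also the equilibrium expectation of the second term in an audit of $v$. Against any audit addressed to her, she therefore gains exactly its expected discrepancy at the equilibrium.

If challenges have positive probability, then player 1 also draws $\alpha$ from the distribution of $\beta$ conditioned on a challenge. The discrepancy of a challenge is antisymmetric in $\alpha$ and $\beta$, so its expectation becomes $0$. Against challenges she thus gains their expected discrepancy at the equilibrium as well.

The gains of the two players sum to $\mathbb E D$, and so $\mathbb ED\le2\varepsilon$. By the equilibrium condition for player 3, each of her actions has expected discrepancy at most $\mathbb ED+2\varepsilon\le\eta$. Applying this to all audits and challenges gives the lemma. ∎

**The assignment.** Call a node $v$ *low* if $A_v,B_v\le0.2$, and *high* if $A_v,B_v\ge0.925$. We assign a Pure-Duel node the value $0$ if its representative is low, $1$ if it is high, and $\bot$ otherwise.

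**Lemma 4.2** (Restoration Lemma). *If a raw node $v$ has $A_v,B_v\le0.4$, then the result of its restoration is low. If $A_v,B_v\ge0.8$, then the result is high.*

*Proof.* Let $\kappa=0.04-\eta>0$, and define
$$f(t)=1.04-(0.96-t^2)^2,\qquad g(t)=(2t-t^2+0.04)^2+0.04.$$
By Lemma 4.1, one round turns an upper bound $t\le0.4$ on both values into the upper bound $f(t)-\kappa$. It turns a lower bound $1-t$, with $t\le0.2$, into the lower bound $1-g(t)+\kappa$.

The function $f$ is convex on $[0.2,0.4]$, with $f(0.2)=0.1936$ and $f(0.4)=0.4$. The function $g$ is convex on $[0.075,0.2]$, with $g(0.075)<0.074$ and $g(0.2)=0.2$. Hence $f(t)\le t$ and $g(t)\le t$ on these intervals.

Each round therefore improves the bound by $\kappa$ until the node is low or high, and later rounds preserve this. ∎

We now check the constraints. In each case we bound the two values of the raw node using Lemma 4.1, and then apply Lemma 4.2.

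**Input nodes.** If $\mu(E)\le0.2$, then the raw values are at most $0.36+\eta\le0.4$. If $\mu(E)\ge0.8$, then they are at least $0.84-\eta\ge0.8$. This proves (S1).

**NOT gates.** A low input gives raw values at least $0.96-\eta\ge0.8$. A high input gives raw values at most $1-0.925^2+\eta\le0.4$.

**AND gates.** One low input gives raw values at most $0.2+\eta\le0.4$. Two high inputs give raw values at least $0.925^2-\eta\ge0.8$.

**OR gates.** Two low inputs give raw values at most $0.36+\eta\le0.4$. One high input gives raw values at least $0.925-\eta\ge0.8$.

**PURIFY gates.** By the last two cases, a pure input is copied to both outputs. For an arbitrary input $u$, put $P=A_uB_u$. If $P\le0.36$, then the first raw node has values at most $0.4$, and the first output is $0$. Otherwise,
$$A_u+B_u-P\ge2\sqrt P-P\ge0.84.$$
The second raw node then has values at least $0.8$, and the second output is $1$.

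**The duel condition.** Fix $\beta$, and let $s_0$ and $s_1$ be the probabilities on the left and right of (S2), respectively. Then
$$\mathbb E_\alpha B_{\mathrm{safe}(\beta,\alpha)}\ge0.925(1-s_1),\qquad\mathbb E_\alpha B_{\mathrm{safe}(\alpha,\beta)}\le1-0.8s_0.$$
Since $2\eta<0.08$, Lemma 4.1 gives $0.8s_0\le0.155+0.925s_1$. Hence $s_0\le0.194+2s_1$.

Thus $\mu$ and the assignment form a solution, and both can be computed from the equilibrium in polynomial time. This proves Theorem 2.2, and therefore Theorem 1.1. ∎

### 4.2 Consequences

Adding players whose actions affect no payoff, or decreasing the error, cannot make the problem easier. The first consequence is then immediate from Theorem 1.1.

**Corollary 4.3.** *The problems $(k,\varepsilon)$-Nash with $k\ge3$ and $0<\varepsilon<1/100$ are polynomial-time equivalent. If one of them can be solved in time $N^{O((\log N)^c)}$ for a constant $c\ge0$, then so can $(k,\delta)$-Nash for every fixed $k\ge2$ and $\delta>0$.*

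The case $c=0$ is the dichotomy stated in the introduction.

Theorem 1.1 of [DLWZ26] states that for all $k\ge2$ and $\delta,\varepsilon\in(0,1)$ there is a number $C$ such that $(k,\delta)$-Nash reduces in deterministic polynomial time to $(C,\varepsilon)$-Nash on symmetric games with payoffs in $\{0,1\}$. Applying it to $(3,1/200)$-Nash, after our reduction, removes the dependence of $C$ on $k$ and $\delta$.

**Corollary 4.4.** *For every $\varepsilon\in(0,1)$ there is a number $C(\varepsilon)$ such that, for all fixed $k\ge2$ and $\delta>0$, $(k,\delta)$-Nash reduces in polynomial time to $(C(\varepsilon),\varepsilon)$-Nash. This holds even for symmetric games with payoffs in $\{0,1\}$.*

The Exponential Time Hypothesis for PPAD asserts that End-of-Line instances of size $n$ require time $2^{\tilde\Omega(n)}$ [BPR16]. Under it, Rubinstein [Rub16] proved that $(2,\delta_0)$-Nash requires time $N^{(\log N)^{1-o(1)}}$ for some unspecified constant $\delta_0>0$. Corollary 4.3 makes the constant explicit at the cost of one more player.

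**Corollary 4.5.** *Assume the Exponential Time Hypothesis for PPAD. For every $0<\varepsilon<1/100$ and every constant $c<1$, no deterministic algorithm solves $(3,\varepsilon)$-Nash in time $N^{O((\log N)^c)}$.*

## References

[Alt94] I. Althöfer. On sparse approximations to randomized strategies and convex combinations. *Linear Algebra and its Applications*, 1994.

[BPR16] Y. Babichenko, C. Papadimitriou, A. Rubinstein. Can almost everybody be almost happy? *ITCS*, 2016.

[Bub79] V. Bubelis. On equilibria in finite games. *International Journal of Game Theory*, 1979.

[CDT09] X. Chen, X. Deng, S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. *Journal of the ACM*, 2009.

[DFHM24] A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Pure-Circuit: Tight inapproximability for PPAD. *Journal of the ACM*, 2024. arXiv:2209.15149.

[DGP09] C. Daskalakis, P. Goldberg, C. Papadimitriou. The complexity of computing a Nash equilibrium. *SIAM Journal on Computing*, 2009.

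[DLWZ26] X. Deng, N. Li, Z. Wang, J. Zhang. Hardness amplification for approximate Nash equilibrium with constantly many players. arXiv:2610.25608, 2026.

[Gea03] J. Geanakoplos. Nash and Walras equilibrium via Brouwer. *Economic Theory*, 2003.

[Gol26] N. Golowich. The fine-grained complexity of approximate Nash equilibrium and free games. arXiv:2609.07136, 2026.

[Huf57] D. Huffman. The design and use of hazard-free switching networks. *Journal of the ACM*, 1957.

[LL26] D. Li, H. Li. A simple algorithm breaking the 1/3 barrier for approximate Nash equilibria in bimatrix games. arXiv:2610.05317, 2026.

[LMM03] R. Lipton, E. Markakis, A. Mehta. Playing large games using simple strategies. *EC*, 2003.

[Rub16] A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. *FOCS*, 2016.

[Rub18] A. Rubinstein. Inapproximability of Nash equilibrium. *SIAM Journal on Computing*, 2018.

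[vN56] J. von Neumann. Probabilistic logics and the synthesis of reliable organisms from unreliable components. In *Automata Studies*, 1956.
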